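\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{On the growth of closed geodesics on $2$-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C22, 57R18, 37J46}

\begin{document}

\begin{abstract}
The number of closed geodesics of length at most $L$ on a compact Riemannian $2$-orbifold is shown to grow at least like $L^2$. This rate is attained by a smooth metric on each $2$-orbifold of positive Euler characteristic, the $2$-sphere included. The same construction gives a sphere with three singular points of order $2$ that has no closed geodesic in its regular part.
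\end{abstract}
\maketitle

\section{Introduction}

Let $N(L)\in[0,\infty]$ be the number of geometrically distinct closed geodesics with length in $(0,L]$ on a compact Riemannian manifold or orbifold. For the $2$-sphere, Bangert \cite{Ba} and Franks \cite{Fr} proved that $N(L)\to\infty$, and Hingston \cite{Hi} obtained a lower bound of order $L/\log L$. Albach \cite{Al} improved this to $\liminf\log N(L)/\log L\ge2$, also for reversible Finsler metrics, and asked whether the exponent is sharp. Infinitely many closed geodesics on spheres of higher dimension were recently announced in \cite{OA}.

Lange \cite{La} proved that $N(L)\to\infty$ on every compact Riemannian $2$-orbifold. We determine the best rate of growth that can be asserted in his theorem. Call a metric \emph{Besse} if its geodesic flow is periodic.

\begin{thmA}
Let $\Orb$ be a compact connected $2$-orbifold.
\begin{enumerate}
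\item[(i)] Every Riemannian metric on $\Orb$ satisfies
\[
\liminf_{L\to\infty}N(L)/L^2>0.
\]
\item[(ii)] If $\chi(\Orb)>0$, then some smooth Riemannian metric on $\Orb$ satisfies
\[
\limsup_{L\to\infty}N(L)/L^2<\infty.
\]
In fact, given a Besse metric $g_0$ on $\Orb$ and $\varepsilon>0$, there are metrics conformal to $g_0$ and arbitrarily $C^\infty$-close to it for which this upper limit is at most $\varepsilon$.
\end{enumerate}
\end{thmA}

For orbifolds covered by a surface, part (i) is classical or follows from Albach's arguments. Its new cases are the bad orbifolds. Part (ii) is, to our knowledge, new even for $S^2$, where it answers Albach's question. Surfaces of revolution are not examples, because their closed geodesics come in continuous families. Albach, Hryniewicz and Oancea \cite{AHO} conjectured that exactly quadratic growth can be reached by perturbing integrable systems, and we follow this suggestion.

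Lange also asked whether a $2$-orbifold with isolated singularities always has a closed geodesic in its regular part. He pointed out a gap in an earlier argument for this \cite{BL} and mentioned the sphere $S^2(2,2,2)$ with three singular points of order $2$ as an open case. The answer is negative.

\begin{thmB}
There are Riemannian metrics on $S^2(2,2,2)$ without any closed geodesic in the regular part, and Riemannian metrics on $S^2(2,2)$ with exactly one. They can be chosen arbitrarily $C^\infty$-close to the metrics of constant curvature $1$.
\end{thmB}

The second statement is optimal by \cite[Prop.~4.5]{La}.

For the lower bound, results of Lange and Albach leave us with a spindle orbifold that carries a simple closed geodesic $c$ without conjugate points. As in \cite{An,HMS,Al} we distinguish other closed geodesics by the way they wind around $c$. We find them, with a linear bound on their length, by embedding the geodesic flows of approximating metrics, with $c$ removed, into Hamiltonian flows on $T^*T^2$. There a theorem of Biran, Polterovich and Salamon \cite{BPS} applies.

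The examples are first built as Reeb flows. Starting from an integrable flow, we destroy the tori of closed orbits one at a time while keeping the flow integrable. We then show that every reversible contact form near that of a Besse metric is, up to a diffeomorphism, the contact form of a Riemannian metric (Theorem \ref{thm:real}). Conformal factors were found by the Nash--Moser method in Guillemin's construction of Zoll surfaces \cite{Gu}. The closest work we know is the recent preprint \cite{PLE}, which applies that method to a local return map of the round sphere in order to produce positive Liouville entropy. An upper bound for $N(L)$ requires control of the entire flow, which Theorem \ref{thm:real} provides.

If $\chi(\Orb)<0$, then $N(L)$ grows at least exponentially, since $\Orb$ is finitely covered by a surface of higher genus. We leave the following open.

\begin{question}
Is there a Riemannian $2$-torus with $N(L)=O(L^2)$? Can a simply connected spindle orbifold have only finitely many closed geodesics in its regular part?
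\end{question}

\section{Preliminaries}

\subsection{Orbifolds}
We use the terminology of \cite[Sec.~2]{La}. All orbifolds are compact and connected, and all metrics are smooth. If $\Orb=\Orb'/G$ for a finite group $G$ of isometries, then projecting and lifting geodesics gives
\begin{equation}\label{eq:cover}
N_{\Orb'}(L)\le|G|\,N_{\Orb}(L),\qquad N_{\Orb}(L)\le N_{\Orb'}(|G|L).
\end{equation}
Every $2$-orbifold is such a quotient, either of a closed orientable surface of positive genus or of a spindle orbifold $S^2(p,q)$ with coprime $p,q\ge1$ \cite[\S2]{Sc}.

Put $m=(p+q)/2$. The Tannery metric (cf.\ \cite[Ch.~4]{Be})
\begin{equation}\label{eq:tannery}
\Bigl(m+\frac{p-q}2\cos r\Bigr)^2dr^2+\sin^2r\,ds^2,\qquad r\in[0,\pi],\ s\in\R/2\pi\Z,
\end{equation}
is a smooth metric on $S^2(p,q)$. In Clairaut's integrals for the time and the angle of a full oscillation the term with $\cos r$ cancels. So a geodesic that crosses the equator $r=\pi/2$ next crosses it in the same sense after time $2\pi m$, with $s$ shifted by $2\pi m$ modulo $2\pi$. In particular this metric is Besse. A $2$-orbifold with $\chi>0$ is a finite quotient of the round sphere, a spindle orbifold, or the quotient of a spindle orbifold by $s\mapsto-s$. Hence it admits a Besse metric.

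\subsection{Unit tangent bundles}\label{sub:unit}
Let $(\Orb,g_0)$ be oriented. Its local groups act freely on unit vectors, so its unit tangent bundle $M$ is a closed $3$-manifold. The geodesic vector field $X_0$ is the Reeb field of the Liouville form $\alpha_0$. For $f\in C^\infty(\Orb)$, rescaling of vectors identifies the geodesic flow of $e^{2f}g_0$ with the flow $\varphi^f_t$ of the Reeb field $X_f$ of $\alpha_f=e^f\alpha_0$. Periods of closed orbits are minimal periods unless stated otherwise. Each closed geodesic corresponds to at most two closed orbits.

The flip $\iota(v)=-v$ reverses these flows. Its fixed points are the unit vectors at singular points of even order. An orientation-reversing map of a circle has a fixed point, so
\begin{equation}\label{eq:flip}
\parbox{0.8\textwidth}{a closed orbit is $\iota$-invariant if and only if the geodesic passes through a singular point of even order.}
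\end{equation}

Given a finite group $G$ of isometries of $g_0$, which may reverse the orientation, the group $\Gamma=G\times\langle\iota\rangle$ acts on $M$. Let $\sgn:\Gamma\to\{\pm1\}$ be the character with kernel $G$. A differential form $\beta$ is \emph{symmetric} if $\gamma^*\beta=\sgn(\gamma)\beta$ for all $\gamma\in\Gamma$. The form $\alpha_0$ is symmetric.

\subsection{Results on periodic orbits}
A closed geodesic on a spindle orbifold is \emph{separating} if it is embedded in the regular part and has at most one singular point on each side. When we speak of conjugate points, geodesics are defined on all of $\R$.

\begin{thm}[Lange \cite{La}]\label{thm:lange}
A Riemannian orbifold $S^2(p,q)$ with $p,q$ coprime has infinitely many closed geodesics, and at least one of them is separating. If a separating geodesic has conjugate points and is disjoint from some geodesic $(0,\infty)\to S^2(p,q)$, then there is a strictly shorter separating geodesic.
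\end{thm}

The first sentence combines the main theorem and Proposition 4.5 of \cite{La}. The shorter geodesic is the curve $\tilde d_1$ constructed in the proof of Proposition 5.3 there.

\begin{thm}[Albach \cite{Al}]\label{thm:annulus}
Let $P$ be an area-preserving homeomorphism of an open annulus of finite area that is isotopic to the identity and has a periodic point. Then, for some $c>0$ and all large $n$, it has at least $cn^2$ periodic orbits of period at most $n$.
\end{thm}

This is stated with logarithms in \cite[Thm.~1.2]{Al}, but the proof in \cite[Sec.~2]{Al}, which rests on \cite{Fr,LC}, gives the form above. It shows that an iterate of $P$, extended to the sphere, either has infinitely many fixed points or has a distinct orbit of period $v$ for each reduced fraction $u/v$ in some open interval.

\begin{thm}[{\cite[Thm.~B]{BPS}}]\label{thm:bps}
Let $H$ be a smooth function with compact support in the open unit cotangent disk bundle of $\R^2/\Z^2$, and let $e\in\Z^2$. If $H\ge|e|$ on the zero section, then the Hamiltonian flow of $H$ has a $1$-periodic solution in the homotopy class $e$.
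\end{thm}

\section{Contact forms realized by Riemannian metrics}

In this section $(\Orb,g_0)$ is oriented, $\chi(\Orb)>0$, and every geodesic has a pair of conjugate points. The last condition holds for Besse metrics, whose normal Jacobi fields are periodic. We fix $G$ and $\Gamma$ as in Section \ref{sub:unit}.

\begin{thm}\label{thm:real}
Every symmetric $1$-form $\alpha$ sufficiently $C^\infty$-close to $\alpha_0$ can be written as $\alpha=\Phi^*\alpha_f$, with a $G$-invariant function $f\in C^\infty(\Orb)$ and a $\Gamma$-equivariant diffeomorphism $\Phi$ of $M$. One can arrange that $f\to0$ in $C^\infty$ as $\alpha\to\alpha_0$.
\end{thm}

For example, the geodesic flow of every reversible Finsler metric near the round metric on $S^2$ is smoothly conjugate to a Riemannian geodesic flow.

We use the Nash--Moser theorem in the following form \cite[III.1.1.3]{Ha}: a smooth tame map between tame Fr\'echet spaces is locally surjective if, on an open set, its derivative has a smooth tame family of right inverses. These come from the next statement, which is proved in the appendix.

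\begin{prp}\label{prp:linear}
For $f$ near $0$ in $C^\infty(\Orb)$, every $\iota$-invariant $h\in C^\infty(M,\R)$ can be written as
\[
h=\dot f+X_fu,\qquad \dot f\in C^\infty(\Orb,\R),\quad u\in C^\infty(M,\R),
\]
where $(\dot f,u)$ is linear in $h$ and a smooth tame function of $(f,h)$.
\end{prp}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Fix a $\Gamma$-invariant metric on $M$. For a small $\Gamma$-invariant vector field $Z$ put $\Phi_Z(v)=\exp_vZ(v)$, and for a $G$-invariant function $f$ put $\mathcal P(f,Z)=\Phi_Z^*\alpha_f$. The spaces of such pairs $(f,Z)$ and of symmetric $1$-forms are tame, being images of averaging projections on spaces of smooth sections over $M$. The map $\mathcal P$ is smooth tame \cite[II.2]{Ha}, and
\[
D\mathcal P(f,Z)(\dot f,\dot Z)=\Phi_Z^*\bigl(\dot f\alpha_f+\mathcal L_Y\alpha_f\bigr),
\quad\text{where}\quad Y(\Phi_Z(v))=(d\exp_v)_{Z(v)}\dot Z(v).
\]
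Here $\dot Z$ is a smooth tame function of $(Z,Y)$. So it suffices to solve $\dot f\alpha_f+\mathcal L_Y\alpha_f=\beta$, for symmetric $\beta$, in a smooth tame way.

The function $\beta(X_f)$ is $\Gamma$-invariant. Write it as $\dot f+X_fu$ by Proposition \ref{prp:linear}. After averaging over $\Gamma$, the function $\dot f$ is $G$-invariant and $u$ is symmetric. The form $\beta-\dot f\alpha_f-du$ vanishes on $X_f$, so it equals $i_{Y_0}d\alpha_f$ for a unique section $Y_0$ of $\ker\alpha_f$. The field $Y=uX_f+Y_0$ is $\Gamma$-invariant and satisfies $\mathcal L_Y\alpha_f=du+i_{Y_0}d\alpha_f=\beta-\dot f\alpha_f$. Hence $\mathcal P$ maps every neighborhood of $(0,0)$ onto a neighborhood of $\alpha_0$.
\end{proof}

\section{Contact forms with few closed orbits}\label{sec:few}

Now let $(\Orb,g_0)$ be oriented and Besse, with $G$ and $\Gamma$ as before. The geodesic flow and $\Gamma$ generate a compact Lie group. Fix a function $h$ on $M$ that is invariant under this group and whose critical set consists of finitely many, say $N_0$, transversally nondegenerate circles. Such functions exist by \cite[Lem.~4.8]{Wa}.

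\begin{dfn}
A \emph{twist region} of a contact form is an open subset of $M$ with coordinates $(\theta,r)\in T^2\times J$, where $J$ is an open interval, in which the Reeb field is $\omega(r)\cdot\partial_\theta$ with $\det(\omega,\omega')\ne0$ everywhere. A torus $T^2\times\{r\}$ is \emph{rational} if its orbits are closed, and their period is then called its period.

An \emph{admissible form} is a symmetric contact form $\alpha$ together with finitely many disjoint twist regions, permuted by $\Gamma$, such that only finitely many closed orbits lie outside these regions and all iterates of these orbits are nondegenerate. We call these orbits \emph{isolated} and put
\begin{align*}
n_\alpha(L)={}&\#\{\text{isolated orbits of period}\le L\}\\
&+2|\Gamma|\,\#\{\text{rational tori of period}\le L\}.
\end{align*}
\end{dfn}

\begin{lem}\label{lem:start}
Given $\varepsilon>0$, there are admissible forms $\alpha$ arbitrarily $C^\infty$-close to $\alpha_0$ with $n_\alpha(L)\le N_0+\varepsilon L^2$ for all $L>0$. Their isolated orbits are the critical circles of $h$, and the tori of their twist regions are components of level sets of $h$.
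\end{lem}

\begin{proof}
After scaling, the flow of $X_0$ is an effective action of $\R/\Z$. The quotient $B$ is a $2$-orbifold with an area form induced by $d\alpha_0$. Nontrivial isotropy groups rotate $\ker\alpha_0$, so the singular points of $B$ are critical for $h$.

Delete from $M$ those components of level sets of $h$ that contain critical points. Finitely many families of tori remain. On each of them, action-angle coordinates on $B$ give coordinates $(t,x,y)\in\R^2/\Z^2\times J$ with $\alpha_0=dt+y\,dx$ and $h=h(y)$. The interval $J$ is bounded, and $\tau=dy/dh>0$ is the period of the Hamiltonian flow of $h$ on $B$. Regard $\tau$ as a function of $h$. It extends smoothly and positively to an end of the family at a local extremum. At an end $h=h_0$ that contains saddles it has the standard form $-a\log|h-h_0|+b$, with $a,b$ smooth and $a(h_0)>0$. Thus $1/\tau$ is bounded, and $(\log\tau)'$ has a limit in $[-\infty,\infty]$ at each end. Choose $\lambda\ne0$ that differs from these limits and is a regular value of $(\log\tau)'$ on every family. Then $(\log\tau)'=\lambda$ holds on finitely many tori only, which we call exceptional.

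For small $\kappa>0$ put $k=1+\kappa e^{\lambda h}$ and $\alpha=\alpha_0/k$. The Reeb field of $\alpha$ projects to $\kappa\lambda e^{\lambda h}$ times the Hamiltonian field of $h$ on $B$. So the only closed orbits in the deleted set are the critical circles. On a family, with dots denoting $d/dy$, the Reeb field has components
\[
\omega=(k-y\dot k,\dot k),\qquad \dot k=\kappa\lambda e^{\lambda h}/\tau,\qquad\det(\omega,\dot\omega)=k\ddot k.
\]
Cutting the families along the exceptional tori therefore produces twist regions. They do not depend on $\kappa$ and are permuted by $\Gamma$.

On a fixed torus the ratio $\omega_1/\omega_2=k/\dot k-y$ is strictly monotone in $\kappa$. At a critical circle, a power of the linearized return map has eigenvalues $\exp(\pm\nu\kappa\lambda e^{\lambda h}/k)$, where $\pm\nu\ne0$ are the eigenvalues of the linearized Hamiltonian field of $h$. So for all but countably many $\kappa$ the exceptional tori contain no closed orbits and none of these eigenvalues is a root of unity. Then $\alpha$ is admissible.

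Finally, $\dot k\ne0$, so a direction occurs at most once in each twist region. For small $\kappa$, a closed orbit of period at most $L$ in such a region has a homology class $(u,v)$ with $1\le u\le2L$ and $1\le|v|\le C\kappa L$. Thus there are at most $C'\kappa L^2$ rational tori of period at most $L$, with $C'$ independent of $\kappa$.
\end{proof}

The next lemma replaces a rational torus by the phase portrait of a pendulum. Infinitely many new rational tori appear inside the separatrices, but they contribute little to the count.

\begin{lem}\label{lem:break}
Let $\alpha$ be admissible, let $S$ be a rational torus and let $0<\delta<1$. There are admissible forms $\alpha'$, arbitrarily $C^\infty$-close to $\alpha$ and equal to $\alpha$ near its isolated orbits, with the following properties.
\begin{enumerate}
\item[(a)] The isolated orbits of $\alpha'$ are those of $\alpha$ and at most $2|\Gamma|$ further orbits for each of the tori $\gamma S$, $\gamma\in\Gamma$.
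\item[(b)] Each of the other rational tori of $\alpha$ corresponds to one rational torus of $\alpha'$. For every $L>0$, at most $\delta L^2$ of the remaining rational tori of $\alpha'$ have period at most $L$.
\item[(c)] Corresponding periods in (a) and (b) differ by a factor of at most $1+\delta$.
\item[(d)] If $G$ is trivial and all tori of the twist regions of $\alpha$ are $\iota$-invariant, then so are those of $\alpha'$, and so are the new isolated orbits.
\end{enumerate}
In particular, $n_{\alpha'}(L)\le n_\alpha((1+\delta)L)+2|\Gamma|\delta L^2$ for all $L>0$.
\end{lem}

\begin{proof}
\emph{Step 1: a normal form.} Let $R$ be the Reeb field, let $S=\{r=0\}$ have period $T$, and write $\alpha=A\cdot d\theta+B\,dr$ in the twist region. The irrational tori are dense and the flow preserves $\alpha$, so $A=A(r)$. The equation $i_Rd\alpha=0$ reads $RB=A'\cdot\omega$. Integration over the tori gives $A'\cdot\omega=0$, and then $B=B(r)$. Also $A'\neq0$, since $d\alpha\ne0$.

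Choose linear coordinates $\theta=(t,x)\in\R/\Z\times\R/2\pi\Z$ with $\omega(0)=(1/T,0)$. From $A'\cdot\omega=0$ we get $A_1'(0)=0$ and $A_1''(0)=-TA_2'(0)\omega_2'(0)\ne0$. So near $S$ we can replace $r$ by a coordinate $z$ with
\[
\alpha(\partial_t)=T-H_0,\qquad H_0=\sigma z^2/2,\qquad\sigma=\pm1.
\]

Irrational tori are orbit closures, and a conjugacy between irrational linear flows is affine. By continuity, the elements of $\Gamma$ map tori to tori affinely, with locally constant linear part. An element $\gamma$ of the stabilizer $\Gamma_S$ of $S$ thus satisfies $\gamma_*\partial_t=\sgn(\gamma)\partial_t$ and preserves $H_0$. It acts on the $(x,z)$-annulus by a map $(x,z)\mapsto(\pm x+v_\gamma(z),\pm z)$. On the circle $z=0$ we obtain a cyclic or dihedral group containing $n\le|\Gamma|$ rotations. After a translation of $x$, this group preserves $\cos nx$. The $\Gamma_S$-average of $\cos nx$ on the annulus has the form $\operatorname{Re}(c(z)e^{inx})$ with $c(0)=1$, and $|c(z)|$ is invariant. After replacing $x$ by $x+\frac1n\arg c(z)$, the function $\cos nx$ is therefore $\Gamma_S$-invariant near $S$.

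Let $\vartheta$ be the average of the forms $\sgn(\gamma)\gamma^*dt$ over $\Gamma_S$. It is closed, invariant under translations of $(t,x)$, and satisfies $\vartheta(\partial_t)=1$. Since $i_{\partial_t}d\alpha=dH_0$, we have
\[
d\alpha=\vartheta\wedge dH_0\pm\mu(z)\,dz\wedge dx\quad\text{with }\mu(0)>0.
\]
Choose $a>0$ so small that the following hold on $U=\{|z|\le a\}$. The distinct $\Gamma$-translates of $U$ are disjoint. The function $\mu$ is positive, and $\mu(z)/|z|$ has negative derivative with respect to $|z|$ for $z\neq0$. The function $T\vartheta(R)$ lies strictly between $(1+\delta)^{-1/2}$ and $(1+\delta)^{1/2}$. We also arrange that both boundary tori of $U$ are irrational.

\emph{Step 2: the perturbation.} Let $\zeta:(-a,a)\to[0,1]$ be smooth, even, compactly supported and equal to $1$ on $[-a/2,a/2]$. For small $\kappa>0$ put
\[
H=\sigma\bigl(z^2/2+\kappa\zeta(z)(1-\cos nx)\bigr),\qquad\alpha'=\alpha-(H-H_0)\vartheta
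\]
on $U$. Extend $\alpha'$ symmetrically to $\Gamma U$ and by $\alpha$ elsewhere. On $U$ we have $d\alpha'=\vartheta\wedge dH\pm\mu\,dz\wedge dx$. So if time is measured by $\int\vartheta$, the new Reeb field $R'$ projects to the Hamiltonian field of $H$ for the area form $\pm\mu\,dz\wedge dx$. For small $\kappa$ the bound on $T\vartheta(R)$ also holds for $R'$. Hence, for both forms,
\begin{equation}\label{eq:period}
\parbox{0.8\textwidth}{the period of a closed orbit in $U$ differs from $T\int\vartheta$ by a factor of at most $(1+\delta)^{1/2}$.}
\end{equation}

For small $\kappa$ the critical points of $H$ are $n$ saddles and $n$ extrema. They give $2n$ closed orbits with $\int\vartheta=1$, and no other closed orbits lie over the separatrices. The remaining level curves $\sigma H=E$ form two families that go around the annulus, with $E>2\kappa$, and $n$ families that surround the extrema, with $0<E<2\kappa$. Let $\tau(E)$ be the period of the Hamiltonian flow on such a curve. The commuting fields $\partial_t$ and $R'$ provide angle coordinates on the tori over a family, in which $R'$ is linear. Its direction is described by the fact that $\int\vartheta$ increases by $\tau(E)$ during one circuit of the level curve. So the family is a twist region if $\tau'$ has no zeros.

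\emph{Step 3: the outer families.} For $2\kappa<E\le a^2/8$ the level curves lie in $\{\zeta=1\}$, and
\[
\tau(E)=\int_0^{2\pi}\frac{\mu(z)}{|z|}\,dx,\qquad|z|=\sqrt{2E-2\kappa(1-\cos nx)}.
\]
Hence $\tau'<0$ there, and $\tau\to\infty$ as $E\to2\kappa$. On $[a^2/8,a^2/2]$ the function $\tau$ converges in $C^1$, as $\kappa\to0$, to its unperturbed counterpart $2\pi\mu(z)/|z|$, so $\tau'<0$ there too. Its value at $\partial U$ is unchanged. On each side of $S$ the old and the new tori therefore realize the same directions, each exactly once. This gives the correspondence in (b). It preserves the homology classes of closed orbits in $U$, so (c) follows from \eqref{eq:period}.

\emph{Step 4: the inner families.} Around the extremum at the origin substitute $\sin(nx/2)=\rho\sin\phi$ and $z=2\sqrt\kappa\,\rho\cos\phi$. Then $E=2\kappa\rho^2$ with $0<\rho<1$, and
\[
\tau=\frac1{n\sqrt\kappa}\int_0^{2\pi}\mu_e(2\sqrt\kappa\,\rho\cos\phi)\,D^{-1/2}\,d\phi,\qquad D=1-\rho^2\sin^2\phi,
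\]
where $\mu_e$ is the even part of $\mu$. Since $\mu_e'(z)=O(z)$, the $\rho$-derivative of the integral is at least
\[
\rho\,(\min\mu_e)\int_0^{2\pi}\sin^2\phi\,D^{-3/2}d\phi-C\kappa\rho\int_0^{2\pi}D^{-1/2}d\phi,
\]
with $C$ independent of $\rho$ and $\kappa$. As $D^{-1/2}\ge1$ is an increasing function of $\sin^2\phi$, Chebyshev's integral inequality gives
\[
\int\sin^2\phi\,D^{-3/2}\ge\int\sin^2\phi\,D^{-1/2}\ge\frac12\int D^{-1/2}.
\]
So for small $\kappa$ we have $\tau'>0$ on the whole family, and $\tau>\tau_0:=2\pi\mu(0)/(n\sqrt\kappa)$.

A torus of this family is rational exactly if $\tau$ is a reduced fraction $u/v$. Its period is then at least $uT/2$ by \eqref{eq:period}, and $1\le v<u/\tau_0$. The family thus contains at most $(2L/T)^2/\tau_0$ rational tori of period at most $L$. There are at most $|\Gamma|^2$ inner families in $\Gamma U$, so (b) holds for small $\kappa$.

The orbits over the saddles are hyperbolic. Those over the extrema are elliptic with rotation number $\pm1/\tau_0$, which we make irrational by the choice of $\kappa$. Then $\alpha'$ is admissible and (a) holds. Its twist regions are the inner and outer families and the components of the old regions minus $\Gamma U$.

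In the situation of (d), the linear part of $\iota$ reverses every vector $\omega(r)$, so it is $-1$. Hence $n=1$, and the invariance of $\cos x$ shows that $\iota$ acts on the annulus by $(x,z)\mapsto(-x,z)$. This map preserves both critical points and every regular level curve of $H$.
\end{proof}

\begin{prp}\label{prp:few}
Given $\varepsilon>0$, there are symmetric contact forms $\alpha$ arbitrarily $C^\infty$-close to $\alpha_0$ that have at most $N_0+\varepsilon L^2$ closed orbits of period at most $L$, for every $L>0$. The critical circles of $h$ are closed orbits of $\alpha$. If $G$ is trivial and every regular component of a level set of $h$ is $\iota$-invariant, then all other closed orbits are $\iota$-invariant.
\end{prp}

\begin{proof}
Take $\beta_0$ from Lemma \ref{lem:start}, with $\varepsilon/2$ in place of $\varepsilon$. We construct admissible forms $\beta_j$ that have no rational torus of period at most $j$ and satisfy
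\[
n_{\beta_j}(L)\le N_0+(1-2^{-j-1})\varepsilon L^2\quad\text{for all }L>0.
\]
The form $\beta_{j-1}$ has finitely many rational tori of period at most $j+1$. Remove them by finitely many applications of Lemma \ref{lem:break}, following them through the correspondences in (b). Newly created tori have period at least $\delta^{-1/2}$. So for small $\delta$ the resulting form $\beta_j$ has both properties. It can be taken as close to $\beta_{j-1}$ as we wish.

Every closed orbit of $\beta_j$ of period at most $j$ is isolated. We claim that there is $\eta_j>0$ with the following property. A contact form that is $\eta_j$-close to $\beta_j$ in $C^2$, and has the same Reeb field along the isolated orbits of $\beta_j$, has no further closed orbit of period at most $j$. Otherwise a sequence of further orbits would converge to an iterate of an isolated orbit. That iterate is nondegenerate, so its continuation is locally unique, a contradiction.

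Choose the successive perturbations so small that the $\beta_j$ converge in $C^\infty$ to a contact form $\alpha$ near $\beta_0$ that is $\eta_j$-close to $\beta_j$ for all $j\ge1$. Along the isolated orbits of $\beta_j$ the forms $\alpha$ and $\beta_j$ agree to infinite order. So the closed orbits of $\alpha$ of period at most $j$ are isolated orbits of $\beta_j$, with the same periods. This proves the bound. The last assertion follows from Lemma \ref{lem:break}(d).
\end{proof}

\section{Proof of the main result}

\subsection{Outline of the proof of the lower bound}
On a closed orientable surface of positive genus, each primitive class $e$ in a rank two summand of $H_1$ contains a closed geodesic of length $O(|e|)$. Primitive vectors have positive density, so Theorem A(i) holds there. By \eqref{eq:cover} it remains to treat $\Orb=S^2(p,q)$ with $p,q$ coprime. We may assume that $N(L)$ is finite for all $L$. By Theorem \ref{thm:lange} there is then a shortest separating geodesic $c$.

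Suppose that $c$ has conjugate points. By Theorem \ref{thm:lange}, every geodesic ray meets $c$. Hence Birkhoff's return map is defined on the open annulus of unit vectors along $c$ that point to one side. It preserves a finite area form and is isotopic to the identity \cite[Sec.~5.1]{La}. The return time is continuous by transversality, and it is bounded near the ends of the annulus because $c$ has conjugate points. So it is bounded. Any closed geodesic other than $c$ gives a periodic point, and Theorem \ref{thm:annulus} yields the quadratic bound.

The remaining case of Theorem A(i) is settled by the next proposition.

\subsection{Separating geodesics without conjugate points}

\begin{prp}
If a metric $g$ on $S^2(p,q)$ has a separating geodesic $c$ without conjugate points, then $\liminf N(L)/L^2>0$.
\end{prp}

\begin{proof}
\emph{Step 1: a model.} On the cotangent bundle let $a$ be the norm of the metric \eqref{eq:tannery}, and let $b(\xi)=\xi(\partial_s)$. The open set $W=\{|b|<a\}$ consists of all nonzero covectors except the multiples of $ds$ along the equator. The Hamiltonian flows of $a$ and $b$ commute. By the description of the geodesics of \eqref{eq:tannery}, they act transitively on each joint level set in $W$, with stabilizer
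\[
\Lambda=\Z(0,2\pi)+\Z(2\pi m,2\pi m).
\]
The covectors at one point of the equator that point to one side of it form a Lagrangian section of these level sets. Flowing out from it identifies $W$ symplectically with
\[
\T\times\mathcal C\subset T^*\T,\qquad\T=\R^2/\Lambda,\qquad\mathcal C=\{(a,b)\in\R^2:|b|<a\}.
\]

The function $F_1=\sqrt{(a^2+b^2)/2}$ is the dual norm of another metric of revolution $g_1$ on $S^2(p,q)$. Its equator is a geodesic of length $2\pi$. The signed $g_1$-distance $y$ from the equator is $\sqrt2\,m(r-\pi/2)$ to first order, so
\[
g_1=dy^2+E_1\,ds^2,\qquad E_1=\frac{2}{1+\sin^{-2}r}=1-\frac{y^2}{4m^2}+O(y^3).
\]
Scale $g$ so that $c$ has length $2\pi$. Each side of $c$ is a disk with at most one singular point. After an orbifold diffeomorphism we may therefore assume that $c$ is the equator and that $(s,y)$ are also Fermi coordinates for $g$. Then, with $K$ the curvature of $g$ along $c$,
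\[
g=dy^2+E\,ds^2,\qquad E=1-K(s)y^2+O(y^3).
\]

Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For small $\delta>0$ put $\zeta_\delta(y)=\zeta(\log|y|/\log\delta)$. Define $g_\delta$ by replacing $E$ with $E_\delta=\zeta_\delta E+(1-\zeta_\delta)E_1$. This metric equals $g_1$ for $|y|\le\delta^2$ and equals $g$ outside $\{|y|\le\delta\}$. Since $y\zeta_\delta'(y)=O(1/|\log\delta|)$, we have $g_\delta\to g$ in $C^1$ as $\delta\to0$, and
\begin{equation}\label{eq:force}
\tfrac12\partial_yE_\delta=-\Bigl(\zeta_\delta K+\frac{1-\zeta_\delta}{4m^2}\Bigr)y+O(y^2)+O\Bigl(\frac{|y|}{|\log\delta|}\Bigr).
\end{equation}
The set $W$ is invariant under the geodesic flows of $g$ and $g_\delta$.

\emph{Step 2: closed geodesics of $g_\delta$.} The dual norm $F_\delta$ of $g_\delta$ equals $F_1$ wherever $|b|/a$ is close enough to $1$. So it extends from $\T\times\mathcal C$ to a smooth homogeneous function on $T^*\T$ minus the zero section, given by $\sqrt{(a^2+b^2)/2}$ outside $\T\times\mathcal C$. The ratio $F_\delta/F_1$ is bounded below by a positive constant independent of $\delta$.

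Identify $\T$ linearly with $\R^2/\Z^2$, and let $|e|$ denote the resulting norm of $e\in\Lambda$. Choose a smooth nonincreasing function $\psi:[0,\infty)\to[0,1]$, equal to $1$ near $0$, such that $\psi(F_\delta)$ has compact support in the open unit disk bundle for all $\delta$. Let $e=(e_1,e_2)\in\Lambda\cap\mathcal C$. Theorem \ref{thm:bps}, applied to $|e|\psi(F_\delta)$ and the class $-e$, gives a closed trajectory of $F_\delta$ in the class $e$ that is traversed in time at most $C|e|$, where $C=\max|\psi'|$. Trajectories outside $\T\times\mathcal C$ move in the direction $(a,b)\notin\mathcal C$, so they cannot represent $e$. We obtain a closed unit speed $g_\delta$-geodesic $\gamma_\delta$ of length at most $C|e|$ whose lift lies in $W$ and represents $e$.

\emph{Step 3: passing to the limit.} Along a sequence $\delta\to0$ the $\gamma_\delta$ converge in $C^1$ to a nonconstant closed $g$-geodesic of length at most $C|e|$. Either its lift lies in $W$ and represents $e$, or it is a $j$-fold cover of $c$ with $j\in\Z\setminus\{0\}$. We rule out the second case.

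In that case write $\gamma_\delta=(s_\delta,y_\delta)$, and let $2k$ be the number of zeros of $y_\delta$ along $\gamma_\delta$. Then $j$ is the winding number of $s_\delta$, and $k$ is the intersection number of the lift with the hypersurface $\{y=0,\ \xi(\partial_y)>0\}$. In the part of $W$ where $\pm b/a$ is close to $1$, both are linear functions of the class in $\Lambda$. On the class $(0,2\pi)$ of a rotation orbit, $(j,k)$ equals $(1,0)$. On the class $(4\pi m,0)$ of a geodesic of \eqref{eq:tannery}, it equals $(\pm2m,2)$. Hence
\[
2\pi j=\pm e_1+e_2,\qquad2\pi mk=e_1.
\]
Since $|e_2|<e_1$, this gives
\begin{equation}\label{eq:jk}
k\ge1,\qquad 2\pi|j|<2k\cdot2\pi m.
\end{equation}

Let $\mu_\delta=\max(|y_\delta|+|\dot y_\delta|)$, which is positive and tends to $0$, and put $Y_\delta=y_\delta/\mu_\delta$. By \eqref{eq:force} and the geodesic equation $\ddot y=\frac12\partial_yE_\delta\,\dot s^2$, the $Y_\delta$ are bounded in $C^2$. Passing to a subsequence, they converge locally in $C^1$ to a nonzero $2\pi|j|$-periodic function $Y$, and $\zeta_\delta(\mu_\delta)\to\kappa\in[0,1]$. At each time where $Y\ne0$ we have
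\[
\zeta_\delta(y_\delta)-\zeta_\delta(\mu_\delta)=O\bigl(\bigl|\log|Y_\delta|\bigr|/|\log\delta|\bigr)\to0.
\]
Dominated convergence now gives
\[
\ddot Y+\Bigl(\kappa K(s_0\pm t)+\frac{1-\kappa}{4m^2}\Bigr)Y=0.
\]
The zeros of $Y$ are therefore simple, so there are exactly $2k$ of them modulo $2\pi|j|$. By \eqref{eq:jk}, two consecutive zeros bound an interval $I$ of length less than $2\pi m$. Multiplying the equation by $Y$ and integrating, we get
\[
0=\kappa\int_I(\dot Y^2-KY^2)+(1-\kappa)\int_I\Bigl(\dot Y^2-\frac{Y^2}{4m^2}\Bigr).
\]
The first integral is positive because $c$ has no conjugate points, and the second by Wirtinger's inequality. This is a contradiction.

So every $e\in\Lambda\cap\mathcal C$ is represented in $W$ by a closed $g$-geodesic of length at most $C|e|$. Distinct primitive classes give distinct closed orbits, and primitive vectors have positive density in the cone $\mathcal C$. The proposition follows.
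\end{proof}

\subsection{Optimality}
We prove Theorem A(ii). Write $\Orb=\Orb'/G$ with $\Orb'$ oriented and $|G|\le2$, and lift the Besse metric $g_0$ to $\Orb'$. Take a symmetric form $\alpha$ from Proposition \ref{prp:few}, with $\varepsilon/4$ in place of $\varepsilon$, so close to $\alpha_0$ that Theorem \ref{thm:real} applies. Its Reeb flow is conjugate to the geodesic flow of a $G$-invariant metric $e^{2f}g_0$, with $f$ as small as we wish. By \eqref{eq:cover}, the induced metric on $\Orb$ satisfies $N(L)\le N_0+\varepsilon L^2$ for all $L>0$. \qed

\section{Closed geodesics in the regular part}

\begin{proof}[Proof of Theorem B]
Let $R_i$ be the rotation of the round sphere by $\pi$ about the coordinate vector $e_i\in\R^3$. Then $S^2(2,2)=S^2/\langle R_2\rangle$ and $S^2(2,2,2)=S^2/\langle R_1,R_2\rangle$. We apply Section \ref{sec:few} to these orbifolds with $G$ trivial.

The fibers of the map $J:T^1S^2\to S^2$, $J(x,v)=x\times v$, are the orbits of the geodesic flow. This map commutes with rotations and satisfies $J\circ\iota=-J$. So $\iota R_i$ changes the sign of $J_i$ and preserves the other two components. The function
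\[
h=J_3^2-J_1^2
\]
descends to the unit tangent bundles of both orbifolds and is invariant under $\iota$ and the flow. As a function of $J\in S^2$ it is Morse, with critical points $\pm e_1,\pm e_2,\pm e_3$. Each regular level has two components, distinguished by the sign of $J_3$ if $h>0$ and by that of $J_1$ if $h<0$.

The reflection $J_2\mapsto-J_2$ preserves each of these components and fixes $\pm e_1$ and $\pm e_3$. So on both orbifolds $\iota$ preserves the regular level components of $h$ and the critical circles over $\pm e_1,\pm e_3$. On $S^2(2,2,2)$ it also preserves the critical circle over $\pm e_2$, because $J_1\mapsto-J_1$ fixes these points. On $S^2(2,2)$ there are two critical circles over $\pm e_2$, and $\iota$ interchanges them.

Let $\alpha$ be given by Proposition \ref{prp:few} for this $h$. In the case of $S^2(2,2,2)$ all its closed orbits are $\iota$-invariant. In the case of $S^2(2,2)$ the only exceptions are two orbits interchanged by $\iota$. By Theorem \ref{thm:real} we have $\alpha=\Phi^*\alpha_f$ with $f$ small and $\Phi\iota=\iota\Phi$. So the same statements hold for the geodesic flow of $e^{2f}g_0$. All singular points have order $2$, and the theorem follows from \eqref{eq:flip}.
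\end{proof}

The argument does not detect singular points of odd order, because $\Phi$ need not preserve the fibers over them.

\section{Appendix}

We prove Proposition \ref{prp:linear}. Throughout, $\|\cdot\|_s$ is the $C^s$-norm on $M$.

\subsection{Fourier modes}
We recall the formalism of Guillemin and Kazhdan \cite{GK}; see also \cite[Ch.~6]{PSU}. Its formulas are local and so hold on orbifolds. Let $V$ generate the rotations $v\mapsto e^{i\theta}v$ of $M$. With $X_\perp=[X_0,V]$, the fields $X_0,X_\perp,V$ form a frame, and $[X_0,X_\perp]=-KV$, where $K$ is the curvature of $g_0$. Put
\[
\Omega_k=\{u\in C^\infty(M,\C):Vu=iku\},\qquad u_k(v)=\frac1{2\pi}\int_0^{2\pi}e^{-ik\theta}u(e^{i\theta}v)\,d\theta.
\]
Then $\Omega_0=C^\infty(\Orb,\C)$, and the projections $\Pi u=\sum_{k\ge1}u_k$ and $\Pi_nu=\sum_{k=1}^nu_k$ are tame. We have $X_f=\eta_f^++\eta_f^-$ with $\eta_f^\pm:\Omega_k\to\Omega_{k\pm1}$, and
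\begin{equation}\label{eq:conf}
\eta_f^+u=e^{(k-1)f}\eta_0^+(e^{-kf}u)\quad\text{for }u\in\Omega_k.
\end{equation}
The space $\Omega_k$ consists of the sections of the $k$-th power of the canonical bundle of $\Orb$. The operator $\eta_0^-$ on it is elliptic, its kernel consists of the holomorphic sections, and its adjoint is $-\eta_0^+$.

\begin{lem}\label{lem:finite}
For each $n\ge1$ there is a smooth tame family of linear maps $S_f$ such that $\Pi X_fS_fh=h$ for all $h\in\Omega_1\oplus\dots\oplus\Omega_n$.
\end{lem}

\begin{proof}
For $k\ge1$ the $k$-th power of the canonical bundle has degree $-k\chi(\Orb)<0$, so it has no nonzero holomorphic section. The self-adjoint elliptic operator $\eta_0^+\eta_0^-$ on $\Omega_k$ is thus invertible, and $\eta_0^-(\eta_0^+\eta_0^-)^{-1}$ is a tame right inverse of $\eta_0^+:\Omega_{k-1}\to\Omega_k$. By \eqref{eq:conf} we obtain a smooth tame family of right inverses of $\eta_f^+$. Put $w_n=w_{n+1}=0$ and solve
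\[
\eta_f^+w_{k-1}=h_k-\eta_f^-w_{k+1}
\]
successively for $k=n,\dots,1$. Then $S_fh=w_0+\dots+w_{n-1}$ has the required property.
\end{proof}

\subsection{An approximate solution}
Modulo the image of $X_f$, any summand of $h$ can be moved along the flow. Conjugate points allow us to move the high frequencies of $h$ into the negative Fourier modes, which $\Pi$ annihilates.

\begin{lem}\label{lem:param}
For $f$ near $0$ there are smooth tame families of linear maps $Q_f,E_f$ on $C^\infty(M,\C)$ with $X_fQ_f=1-E_f$ and
\[
\|(E_fh)_k\|_s\le C_s\,k^{-3}(1+\|f\|_{s+8})\|h\|_0\quad\text{for all }k\ge1,\ s\ge0.
\]
\end{lem}

\begin{proof}
Let $0\ne\xi\in T_y^*M$ with $\xi(X_0)=0$. By the bracket relations, the function $t\mapsto\xi((\varphi^0_t)_*V)$ is a nonzero solution of the scalar Jacobi equation along the geodesic $t\mapsto\varphi^0_{-t}(y)$. That geodesic has conjugate points, so by Sturm's separation theorem the function has a zero, where it changes sign. Thus every nonzero covector $\xi$ satisfies $\xi(X_0)\ne0$, or $\xi((\varphi_t^0)_*V)<0$ for some $t$. Both conditions are open.

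By compactness and a partition of unity we can therefore write the identity as a finite sum of operators $A_j$, given in charts by
\[
A_jh(y)=(2\pi)^{-3}\zeta_j(y)\int_{\mathcal C_j}e^{iy\cdot\xi}\,\widehat{\psi_jh}(\xi)\,d\xi,
\]
where $\zeta_j,\psi_j$ are smooth cutoff functions in the chart and $\mathcal C_j\subset\R^3$ is a measurable cone, so that the following holds. There are bounded open intervals $I_j$ and a constant $c>0$ such that
\begin{equation}\label{eq:cone}
|\xi\cdot X_f(y)|\ge c|\xi|\quad\text{or}\quad\xi\cdot\bigl((\varphi_t^f)_*V\bigr)(y)\le-c|\xi|
\end{equation}
whenever $y\in\operatorname{supp}\zeta_j$, $\xi\in\mathcal C_j$, $t\in I_j$ and $\|f\|_2$ is small. The $A_j$ do not depend on $f$ and satisfy $\|A_jh\|_s\le C_s\|h\|_{s+4}$.

Choose $\rho_j\in C_c^\infty(I_j)$ with integral $1$ and put
\begin{align*}
Q_fh&=-\sum_j\int\rho_j(t)\int_0^t(A_jh)\circ\varphi^f_{t'}\,dt'\,dt,\\
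E_fh&=\sum_j\int\rho_j(t)\,(A_jh)\circ\varphi_t^f\,dt.
\end{align*}
Then $X_fQ_f=1-E_f$. Both families are smooth tame, because composition is, and so is the flow of a vector field over a bounded time interval.

For the estimate put $Y(t,\theta,v)=\varphi_t^f(e^{i\theta}v)$, $\lambda=|\xi|+k$ and $\phi=(\xi\cdot Y-k\theta)/\lambda$. Then
\[
(E_fh)_k(v)=(2\pi)^{-4}\sum_j\int_{\mathcal C_j}\widehat{\psi_jh}(\xi)\,\mathcal I_j\,d\xi,\qquad
\mathcal I_j=\iint\rho_j(t)\zeta_j(Y)e^{i\lambda\phi}\,dt\,d\theta.
\]
We have
\[
\lambda\,\partial_t\phi=\xi\cdot X_f(Y),\qquad\lambda\,\partial_\theta\phi=\xi\cdot\bigl((\varphi_t^f)_*V\bigr)(Y)-k.
\]
In the first case of \eqref{eq:cone}, $\lambda|\partial_t\phi|\ge c|\xi|$ and $\lambda|\partial_\theta\phi|\ge k-C|\xi|$. In the second, $\lambda|\partial_\theta\phi|\ge c|\xi|+k$. So $|\nabla_{t,\theta}\phi|$ has a uniform positive lower bound on the support of the integrand.

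Consider products of a uniformly bounded smooth function of the $1$-jet of $Y$ with derivatives $\partial^{\beta_i}Y$, $|\beta_i|\ge2$. Call $\sum(|\beta_i|-1)$ the weight of such a product. A derivative of $\mathcal I_j$ of order at most $s$ in $v$ is a sum of terms $\lambda^l\iint a\,e^{i\lambda\phi}$ with $l\le s$ and with $a$ of weight at most $s-l$. Integrate such a term by parts $l+6$ times in $(t,\theta)$, using
\[
e^{i\lambda\phi}=\frac{\nabla\phi\cdot\nabla e^{i\lambda\phi}}{i\lambda|\nabla\phi|^2}.
\]
Each step gains a factor $\lambda^{-1}$ and raises the weight by at most $1$. Since $Y$ is bounded in $C^1$, the interpolation inequalities bound a product of weight at most $s+6$ by $C_s(1+\|Y\|_{s+7})$. By Gronwall's inequality and interpolation,
\[
\|Y\|_{s+7}\le C_s(1+\|X_f\|_{s+7})\le C_s'(1+\|f\|_{s+8}).
\]
Hence $\|\mathcal I_j\|_s\le C_s(|\xi|+k)^{-6}(1+\|f\|_{s+8})$. As $|\widehat{\psi_jh}|\le C\|h\|_0$, integration over $\xi\in\R^3$ gives the estimate.
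\end{proof}

\subsection{Proof of Proposition \ref{prp:linear}}
Restrict to $\|f\|_8<1$, and let $B_f=(\Pi-\Pi_n)E_f$ act on the image of $\Pi$. By Lemma \ref{lem:param} we can fix $n$ so large that $\|B_fh\|_0\le\frac12\|h\|_0$. The same lemma then gives
\[
\|B_f^{\,l}h\|_s\le C_s2^{-l}(1+\|f\|_{s+8})\|h\|_0\quad\text{for }l\ge1.
\]
So $1-B_f$ is invertible and its inverse satisfies tame estimates. The inverse is continuous in $(f,h)$ by the resolvent identity, and hence smooth tame by \cite[II.3.1.1]{Ha}. Lemmas \ref{lem:finite} and \ref{lem:param} show that, on the image of $\Pi$,
\[
\Pi X_f(Q_f+S_f\Pi_nE_f)=1-\Pi E_f+\Pi_nE_f=1-B_f.
\]
Therefore $w=(Q_f+S_f\Pi_nE_f)(1-B_f)^{-1}\Pi h$ solves $\Pi X_fw=\Pi h$.

Now let $h$ be real and $\iota$-invariant. It has only even modes, and $h=h_0+2\operatorname{Re}\Pi h$. Put $w'=w_1+w_3+w_5+\cdots$. For even $k\ge2$ we have
\[
(X_fw')_k=\eta_f^+w_{k-1}+\eta_f^-w_{k+1}=(X_fw)_k=h_k.
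\]
The only other mode of $X_fw'$ is $\eta_f^-w_1\in\Omega_0$. So
\[
u=2\operatorname{Re}w',\qquad\dot f=h_0-2\operatorname{Re}\eta_f^-w_1
\]
satisfy $h=\dot f+X_fu$. They are linear in $h$ and smooth tame in $(f,h)$. \qed

\end{document}
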